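\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem*{LW}{Conjecture (Lang--Waldschmidt)}
\theoremstyle{definition}
\newtheorem{question}{Question}[section]
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\eps{\varepsilon}
\def\bh{\mathbf{h}}

\begin{document}

\title[The Lang--Waldschmidt conjecture is false]{The Lang--Waldschmidt conjecture on linear forms in logarithms is false}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Effective results on Thue equations depend on lower bounds for linear forms in logarithms. In 1978, Lang and Waldschmidt conjectured the optimal shape of such a bound: a nonzero number $a_1^{b_1}\cdots a_m^{b_m}-1$, with integers $a_i>0$ and $b_i\ne0$, should have absolute value at least $C(\eps)^m\max|b_i|\,/\,|a_1\cdots a_mb_1\cdots b_m|^{1+\eps}$. We disprove this conjecture. An explicit family with six logarithms violates it for every $\eps<1/9$. The conjecture remains false when the lower bound is divided by any fixed power of $\max\{a_i,|b_i|\}$, even if the $a_i$ are distinct primes. Its version for rational numbers $a_i$ fails for two logarithms.
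\end{abstract}

\maketitle

\noindent
{\tt Key words:} Linear forms in logarithms, Lang--Waldschmidt conjecture, Egyptian fractions, Legendre polynomials.

\smallskip
\noindent
{\tt AMS Classification:} Primary: 11J86, \quad Secondary: 11D68, 11D59.

\section{Introduction}

In 1990, E.~Thomas \cite{T} used Baker's method on the family of Thue equations attached to the simplest cubic fields. In 2015, C.~Levesque and M.~Waldschmidt \cite{LW} replaced the roots $\lambda_0,\lambda_1,\lambda_2$ of the $n$-th form of this family by their $s$-th powers. For the resulting inequalities $0<|F_{n,s}(x,y)|\le M$, with $n\ge3$ and $s\ge1$, they obtained
$$
\log\max\{|x|,|y|\}\ll(\log M+s\log n)(\log n)^2\log\log n,
$$
and they conjectured a much smaller bound. Here, as in most applications of Baker's method, the loss comes from the available lower bounds for linear forms in logarithms. This leads to the basic question of how small such a form can be. Since 1978 the expected answer has been a conjecture of S.~Lang and M.~Waldschmidt, which we now recall.

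\smallskip
For positive integers $a_1,\dots,a_m$ and nonzero integers $b_1,\dots,b_m$, put
$$
\Lambda=\sum_{i=1}^m b_i\log a_i,\qquad
A=\max_i a_i,\qquad B=\max_i|b_i|,\qquad
\Pi=\prod_{i=1}^m a_i|b_i|.
$$

\begin{LW}
For every $\eps>0$ there is a constant $C(\eps)>0$ such that, whenever $\Lambda\neq0$,
\begin{equation}\label{eq:LW}
\bigl|a_1^{b_1}\cdots a_m^{b_m}-1\bigr|\ge \frac{C(\eps)^m\,B}{\Pi^{1+\eps}}.
\end{equation}
\end{LW}

See \cite[pp.~212--217]{La}, \cite[Conjecture 2.5]{W2} and, with $C(\eps)$ in place of $C(\eps)^m$, \cite[Conjecture 5.1]{P}. When $|\Lambda|\le1$, the left-hand side of \eqref{eq:LW} lies between $|\Lambda|/2$ and $2|\Lambda|$, so we work with $|\Lambda|$. The conjecture comes from counting the linear forms of a given size and assuming that their values are well spread. For positive rational numbers $a_i$, the same count leads to the version of \eqref{eq:LW} in which $\Pi$ is replaced by
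$$
\Pi^*=\prod_{i=1}^m H(a_i)^2|b_i|,
$$
where $H(p/q)=\max\{p,q\}$ for coprime positive integers $p$ and $q$.

\smallskip
Our main result is that both versions are false, however the constant is allowed to depend on $m$.

\begin{theorem}\label{th:main}
The Lang--Waldschmidt conjecture is false. More precisely:

{\rm (i)} For every $\kappa>0$ there exist an integer $m$ and infinitely many tuples $(a_1,\dots,a_m,b_1,\dots,b_m)$, where the $a_i$ are pairwise distinct primes and the $b_i$ are nonzero integers, such that
$$
0<|\Lambda|<\frac{1}{(AB)^{\kappa}\,\Pi}.
$$

{\rm (ii)} For $N\ge4$, put $t=2^N+1$ and
\begin{align*}
\Lambda={}&N(35t-175)\log2+(35t+175)\log(t+1)\\
&+112\log(t+5)-112\log(t-5)\\
&-(35t+225)\log(t+7)-(35t-225)\log(t-7).
\end{align*}
Then $\Lambda>0$, and for every $\eps<1/9$ the quotient $\Lambda\,\Pi^{1+\eps}/B$ tends to $0$ as $N\to\infty$.

{\rm (iii)} There is an explicit sequence of nonzero linear forms
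$$
\Lambda=b_1\log a_1+b_2\log a_2,
$$
with positive rational numbers $a_1,a_2$ and nonzero integers $b_1,b_2$, along which $|\Lambda|\,(\Pi^*)^{1+\eps}/B$ tends to $0$ for every $\eps<1/40$.
\end{theorem}

Part (ii) alone disproves the conjecture. Its proof is short and can be checked by hand (see \S\ref{sec:numerical}).

\smallskip
Part (i) is the strongest statement. Since $\Pi\le(AB)^m$, its tuples satisfy
$$
0<|\Lambda|<(AB)^{-\kappa/2}\,\Pi^{-1-\kappa/(2m)}.
$$
Thus \eqref{eq:LW} cannot be repaired by deleting the factor $B$, nor by dividing the right-hand side by a fixed power of $AB$, nor by asking that the $a_i$ be multiplicatively independent.

\smallskip
In all our examples, a logarithm of a number close to $1$ is multiplied by a coefficient of about the inverse size. The same situation occurs in \cite{LW}, where $\log|\lambda_2|$ is about $1/n$ and its coefficient may be as large as $n$. For parts (i) and (ii), we attach to every set $R$ of $n$ positive integers a linear form in the $2n$ numbers $\log(t\pm u)$, $u\in R$, of size $t^{3-4n}$. Its coefficients are polynomials in $t$ of degree at most $1$. The two coefficients belonging to $u$ are constant exactly when
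\begin{equation}\label{eq:balanced}
\sum_{v\in R,\ v\ne u}\frac1{v^2-u^2}=0.
\end{equation}
Each such $u$ divides $\Pi$ by $t^2$ and leaves the order of $\Lambda$ unchanged. Part (ii) comes from the arithmetic progression of squares $1,25,49$. For part (i) we need sets in which \eqref{eq:balanced} holds for arbitrarily many $u$. We find them in \S\S\ref{sec:negligible}--\ref{sec:balanced} by proving a theorem on simultaneous Egyptian fractions (Proposition \ref{prop:egypt}). Part (iii) uses a different construction, based on the Legendre polynomial of degree $13$.

\smallskip
Theorem \ref{th:main} does not disprove the weaker conjectures in which $1+\eps$ is replaced by an unspecified constant, such as \cite[Conjecture 14.25]{W1}. Nor does it contradict the conjecture of \cite{LW} on twisted Thue equations. Lemma \ref{lem:lower} and the remark at the end of \S\ref{sec:form} suggest the following question, which we leave open.

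\begin{question}
Given $m$ and $\eps>0$, is there a constant $C(m,\eps)>0$ such that every nonzero $\Lambda$ with positive integers $a_i$ satisfies $|\Lambda|\ge C(m,\eps)\,\Pi^{-2-\eps}$?
\end{question}

\section{Related results}

The classical estimates of A.~Baker and G.~W\"ustholz \cite{BW} (1993) and of E.~M.~Matveev \cite{Ma} (2000) have the shape
$$
\log|\Lambda|\ge -C(m)(\log a_1)\cdots(\log a_m)\log(2B)\qquad(a_i\ge2).
$$
The conjecture would have replaced this product by a sum, with the best possible constant. In 1999, F.~Halter-Koch, G.~Lettl, A.~Peth\H{o} and R.~F.~Tichy \cite{HLPT} solved families of Thue equations of arbitrary degree under a weak form of the conjecture, with an unspecified constant. That hypothesis is not affected by our theorem. The sharp form \eqref{eq:LW} is used as a hypothesis in, for instance, \cite[\S5]{P}. For recent work on the equations of \cite{LW}, see \cite{HZ,HPZ}.

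\smallskip
Two results show where counterexamples have to be sought. When the $a_i$ are fixed multiplicatively independent rational numbers, G.~V.~Chudnovsky \cite{Ch} obtained in 2026 the ineffective bound $|\Lambda|\gg B^{-m-\eps}$, which is close to the predicted $B^{1-m-\eps}$. When the $b_i$ are fixed, the $abc$ conjecture gives $|\Lambda|\gg(a_1\cdots a_m)^{-1-\eps}$, as predicted. In our examples the $a_i$ and the $b_i$ grow together. We know of no earlier counterexample to \eqref{eq:LW}.

\smallskip
Sums of values of a single rational function, with repetitions allowed, were studied by B.-H.~Im and M.~Larsen \cite{IL}. We need several functions at once, and distinct arguments. Our count of subsets by a Fourier integral follows the method introduced for unit fractions by E.~Croot \cite{Cr} and developed by T.~Bloom \cite{Bl}. In particular, we take from them the idea of placing the mean at the target so that the major arc is positive. The minor arcs require a different argument (\S\ref{sec:minor}). It combines the classical elimination of terms by finite differences with the homogeneity of $1/n$.

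\smallskip
The only deep result that we use is the following theorem of T.~Tao and T.~Ziegler \cite{TZ}. It serves only to make the $a_i$ prime in part (i).

\begin{theorem}[Tao--Ziegler]\label{th:TZ}
Let $P_1,\dots,P_m\in\Z[Y]$ vanish at $0$, and let $\delta>0$. There are infinitely many pairs of positive integers $(x,y)$ with $y\le x^\delta$ such that $x+P_1(y),\dots,x+P_m(y)$ are all prime.
\end{theorem}

\section{A remark in the opposite direction}

We first determine how small a linear form can be along a polynomial family. The argument is the one behind the Mason--Stothers theorem.

\begin{lemma}\label{lem:lower}
Let $a_i,b_i\in\R[t]$ for $1\le i\le m$. Assume that the $a_i$ have positive leading coefficients, that $a_1\cdots a_m$ has $r\ge1$ distinct complex roots, and that $\deg b_i\le\beta$ for all $i$. If $\Lambda(t)=\sum_i b_i(t)\log a_i(t)$ does not vanish identically for large $t$, then
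$$
|\Lambda(t)|\gg t^{-(\beta+1)(r-1)}\qquad(t\to\infty).
$$
\end{lemma}

\begin{proof}
For large $t$ we have $\Lambda(t)=p(t)\log t+S(t)$, where $p$ is a polynomial and $S$ is meromorphic at infinity. If $p\ne0$, or if $S$ does not vanish at infinity, then $|\Lambda(t)|\gg1$. Otherwise $\Lambda$ has a zero of some finite order $\nu\ge1$ at infinity, and its $(\beta+1)$-th derivative has there a zero of order $\nu+\beta+1$. This derivative is a nonzero rational function with at most $r$ poles, each of order at most $\beta+1$. Hence $\nu+\beta+1\le(\beta+1)r$.
\end{proof}

Take $\beta=1$ and suppose that the $a_i$ have degree $1$ and distinct roots. The lemma gives $|\Lambda|\gg t^{2-2m}$. If every $b_i$ has degree $1$, then $B/\Pi\asymp t^{1-2m}$, in agreement with \eqref{eq:LW}. If some of the $b_i$ are constant, then $B/\Pi$ increases, whereas the bound of the lemma stays the same. Our construction exploits this difference.

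\section{The linear form attached to a finite set}\label{sec:form}

Let $R$ be a set of $n\ge2$ positive real numbers. An element $u\in R$ is called \emph{balanced} if it satisfies \eqref{eq:balanced}. For $u\in R$ put
$$
d_u=\prod_{v\ne u}\frac1{(u^2-v^2)^{2}},\qquad
c_u=2d_u\sum_{v\ne u}\frac1{v^2-u^2},\qquad
e_u=uc_u+\frac{d_u}{2u},
$$
where $v$ runs over $R\setminus\{u\}$. If $u$ is balanced, then $c_u=0$ and $e_u\ne0$. For $t>\max R$ define
$$
L_R(t)=\sum_{u\in R}\Bigl((c_ut+e_u)\log(t+u)+(c_ut-e_u)\log(t-u)\Bigr).
$$

\begin{lemma}\label{lem:form}
We have $\sum_{u\in R}c_u=0$ and $L_R(t)>0$. As $t\to\infty$,
$$
L_R(t)=\frac{t^{3-4n}}{(2n-1)(4n-3)}\bigl(1+O(t^{-2})\bigr).
$$
\end{lemma}

\begin{proof}
The numbers $c_u$ and $d_u$ are the coefficients of the partial fraction decomposition
$$
\prod_{u\in R}\frac1{(x-u^2)^2}=\sum_{u\in R}\Bigl(\frac{c_u}{x-u^2}+\frac{d_u}{(x-u^2)^2}\Bigr).
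$$
Write the expansion of this function at infinity as $\sum_{j\ge0}S_jx^{-j-1}$. The right-hand side gives
$$
S_j=\sum_{u\in R}\bigl(c_uu^{2j}+jd_uu^{2j-2}\bigr).
$$
The left-hand side shows that $S_j=0$ for $j<2n-1$, that $S_{2n-1}=1$, and that $S_j\ge0$ for all $j$. In particular $\sum c_u=S_0=0$. The terms in $\log t$ therefore cancel in $L_R(t)$, and
\begin{align*}
L_R(t)&=\sum_{u\in R}\Bigl(c_u\,t\log\Bigl(1-\frac{u^2}{t^2}\Bigr)+e_u\log\frac{t+u}{t-u}\Bigr)\\
&=\sum_{j\ge1}t^{1-2j}\sum_{u\in R}\Bigl(-\frac{c_uu^{2j}}{j}+\frac{2c_uu^{2j}+d_uu^{2j-2}}{2j-1}\Bigr)
=\sum_{j\ge1}\frac{S_j\,t^{1-2j}}{j(2j-1)}.
\end{align*}
The lemma follows.
\end{proof}

\begin{remark}
Among real numbers it is easy to balance all but two elements. Let $P_{n-1}$ be the Legendre polynomial of degree $n-1$. Choose $R$ so that the numbers $u^2-2$ are the Lobatto nodes, that is, the $n$ zeros of $\varphi(z)=(1-z^2)P'_{n-1}(z)$. Condition \eqref{eq:balanced} means that $\varphi''(u^2-2)=0$. Since $\varphi'=-n(n-1)P_{n-1}$, it holds for $n-2$ elements of $R$. Then $\Pi\asymp t^{2n+4}$, while $L_R(t)\asymp t^{3-4n}$. So for real polynomial families with $\beta=1$, the bound $|\Lambda|\gg\Pi^{-2}$ given by Lemma \ref{lem:lower} has the best possible exponent. The difficulty in Theorem \ref{th:main} is that $R$ must consist of rational numbers.
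\end{remark}

\section{Proof of the second part of Theorem \ref{th:main}}

Take $R=\{1,5,7\}$. The element $5$ is balanced, because $49-25=25-1$. With $d=1152^{-2}$ we find
\begin{gather*}
(d_1,d_5,d_7)=(d,4d,d),\qquad (c_1,c_5,c_7)=\Bigl(\frac d8,\,0,\,-\frac d8\Bigr),\\
(e_1,e_5,e_7)=\Bigl(\frac{5d}8,\,\frac{2d}5,\,-\frac{45d}{56}\Bigr).
\end{gather*}
Hence $(280/d)L_R(t)$ is equal to
\begin{equation}\label{eq:six}
35t\log\frac{t^2-1}{t^2-49}+175\log\frac{t+1}{t-1}+112\log\frac{t+5}{t-5}-225\log\frac{t+7}{t-7}.
\end{equation}
For $t=2^N+1$ we have $\log(t-1)=N\log2$, so \eqref{eq:six} is the number $\Lambda$ of part (ii). By Lemma \ref{lem:form}, $\Lambda>0$ and $\Lambda\sim8257536\,t^{-9}$.

Five of the six numbers $a_i$ have size $t$, and the sixth is $2$. One coefficient has size $Nt$, three have size $t$, and two are constant. Thus $\Pi\asymp Nt^9$ and $B\asymp Nt$, and
$$
\frac{\Lambda\,\Pi^{1+\eps}}{B}\asymp N^{\eps}\,t^{9\eps-1}.
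$$
This tends to $0$ when $\eps<1/9$. \qed

\section{Negligible functions}\label{sec:negligible}

We now prepare the proof of part (i). Up to the end of \S\ref{sec:balanced}, the letter $X$ denotes a positive integer tending to infinity, possibly along a subsequence, and the symbol $o$ refers to this limit. We write $\|\xi\|$ for the distance from the real number $\xi$ to $\Z$, and $|w|$ for the Euclidean norm of a vector $w$.

Let $\phi\colon\Z^l\to\R$ be a function depending on $X$, with $l$ fixed. We say that $\phi$ is \emph{negligible} if there is a constant $c>0$ such that
$$
\sum_{x\in\Z^l\cap[-cX,cX]^l}\|\phi(x)\|=o(X^l).
$$
The same estimate then holds for every smaller $c$. Adding or removing a variable on which $\phi$ does not depend has no effect on this property.

\begin{lemma}\label{lem:negl}
{\rm (a)} A linear combination of negligible functions, with integer coefficients independent of $X$, is negligible.

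{\rm (b)} If $\phi\colon\Z^l\to\R$ is negligible and $T\colon\Z^{l'}\to\Z^l$ is a linear map of rank $l$, independent of $X$, then $\phi\circ T$ is negligible.

{\rm (c)} For every real $\xi$ and every positive integer $Z$,
$$
\frac1Z\sum_{z=1}^Z\|z\xi\|\ge\frac1{32}\min\{1,\,Z\|\xi\|\}.
$$
\end{lemma}

\begin{proof}
Part (a) is the triangle inequality. For (b), choose $c'>0$ such that $T$ maps $[-c'X,c'X]^{l'}$ into $[-cX,cX]^l$. Each fibre of $T$ has $O(X^{l'-l})$ integer points in the first box, which gives the result.

For (c) we may assume $0\le\xi\le1/2$. If $Z\xi\le1/2$, the mean is $(Z+1)\xi/2$. Suppose $Z\xi>1/2$, so that $Z\ge2$, and put $z_0=\lceil1/(8\xi)\rceil$. If $\xi\ge1/8$ then $z_0=1$, and otherwise $1/8\le z_0\xi<1/4$. In both cases $z_0\le Z/2$ and $\|z_0\xi\|\ge1/8$. Summing the inequality $\|z\xi\|+\|(z+z_0)\xi\|\ge1/8$ over $1\le z\le Z-z_0$ shows that the mean is at least $1/32$.
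\end{proof}

\section{Admissible fractions}\label{sec:admissible}

Fix an integer $k\ge1$ and a vector $v\in\Q^k$. Implied constants may depend on both. Put $I=\{\pm1,\dots,\pm k\}$, and for real $u\notin I$ define
$$
f(u)=\bigl(f_1(u),\dots,f_k(u)\bigr),\qquad
f_i(u)=\frac1{u-i}-\frac1{u+i}=\frac{2i}{u^2-i^2}.
$$
Our aim is to write $v$ as a sum of values of $f$ at distinct positive rational numbers.

Let $Y=X/\log X$, and let $Q$ be the least common multiple of the positive integers up to $Y$. By Chebyshev's estimates,
\begin{equation}\label{eq:Q}
\log Q\asymp X/\log X.
\end{equation}

\begin{lemma}\label{lem:divisors}
Uniformly for $X\le Z\le X(\log X)^2$, all but $o(Z)$ of the integers in $[-Z,Z]$ divide $Q$.
\end{lemma}

\begin{proof}
A nonzero integer of $[-Z,Z]$ which does not divide $Q$ is a multiple of a prime power $q$ with $Y<q\le Z$. By Mertens' theorem, the sum of $1/q$ over these prime powers is $\log\log Z-\log\log Y+o(1)=o(1)$.
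\end{proof}

A pair $(r,s)\in\Z^2$ is called \emph{admissible} if $rs\ne0$ and if $r-is$ divides $Q$ for every $i\in I$. In that case $u=|r/s|$ is positive and does not belong to $I$. Since $f$ is even,
\begin{equation}\label{eq:frs}
f_i(u)=\frac{s}{r-is}-\frac{s}{r+is}\in Q^{-1}\Z\qquad(1\le i\le k).
\end{equation}
Let $U$ be the set of the numbers $|r/s|$, where $(r,s)$ is admissible and $|r|,|s|\le X$. From \eqref{eq:frs}, summing first over $r$ in the last estimate, we get
\begin{equation}\label{eq:U}
\#U\le X^2,\qquad \max_{u\in U}|f(u)|\ll X,\qquad \sum_{u\in U}|f(u)|\ll X^2\log X.
\end{equation}

The mean of the sums of $f$ over the subsets of $U$ is $\frac12\sum_{u\in U}f(u)$. The next lemma moves this mean close to the target.

\begin{lemma}\label{lem:centre}
For large $X$ there is a finite set $V$, disjoint from $U$ and consisting of numbers $|r/s|$ with $(r,s)$ admissible, such that
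$$
\frac12\sum_{u\in U}f(u)+\sum_{u\in V}f(u)=v+O(1).
$$
\end{lemma}

\begin{proof}
Let $1\le i\le k$ and $\sigma=\pm1$. When $u$ tends to $i$ from the appropriate side, $\sigma f_i(u)$ tends to $+\infty$ and the other components of $f$ stay bounded. So we can fix a compact interval $E_{i,\sigma}\subset(0,k+1)\setminus\Z$, of positive length, on which
$$
\sigma f_i(u)\ge1+\sum_{j\ne i}|f_j(u)|.
$$
Let $K\ge1$ be an upper bound for $|f|$ on these $2k$ intervals.

Let $w\in\R^k$ satisfy $|w|\ge K^2\sqrt k$. Choose $i$ with $|w_i|$ maximal, and let $\sigma$ be the sign of $w_i$. For every $u\in E_{i,\sigma}$ we have $w\cdot f(u)\ge|w_i|\ge|w|/\sqrt k$. Therefore $|w-f(u)|^2\le|w|^2-|w|/\sqrt k$, and so
\begin{equation}\label{eq:greedy}
|w-f(u)|\le|w|-\frac1{2\sqrt k}.
\end{equation}

Each $E_{i,\sigma}$ contains $\gg(X\log X)^2$ reduced fractions $r/s$ with $X<s\le X\log X$, and none of them lies in $U$. For $j\in I$, the integer $r-js$ has absolute value at most $(2k+1)X\log X$, and it takes each value for at most $X\log X$ of these fractions. By Lemma \ref{lem:divisors}, all but $o((X\log X)^2)$ of the pairs $(r,s)$ are thus admissible.

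Start from $w=v-\frac12\sum_{u\in U}f(u)$. As long as $|w|\ge K^2\sqrt k$, choose an unused admissible fraction $u$ of this kind in the interval determined by $w$, put it in $V$, and replace $w$ by $w-f(u)$. By \eqref{eq:U} and \eqref{eq:greedy}, there are $O(X^2\log X)$ steps. For large $X$ the supply of fractions is therefore never exhausted.
\end{proof}

\section{An estimate on the minor arcs}\label{sec:minor}

If $\theta\in Q\Z^k$, then $\theta\cdot f(u)$ is an integer for every $u\in U$. We need an approximate converse.

\begin{lemma}\label{lem:inverse}
Let $\theta=(\theta_1,\dots,\theta_k)\in\R^k$ depend on $X$, and assume that
\begin{equation}\label{eq:hyp}
\sum_{u\in U}\|\theta\cdot f(u)\|^2=o(X).
\end{equation}
Then the distance from each $\theta_i$ to $Q\Z$ is $o(1/X)$.
\end{lemma}

\begin{proof}
Put $\theta_{-i}=-\theta_i$. For $i\in I$ define $g_i\colon\Z\to\R$ by $g_i(0)=0$ and $g_i(n)=\theta_i/n$ for $n\ne0$. For all integers $n$ and $\lambda\ne0$ we have
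\begin{equation}\label{eq:hom}
\lambda\,g_i(\lambda n)=g_i(n).
\end{equation}
Define
$$
F(r,s)=\sum_{i\in I}s\,g_i(r-is)\qquad\bigl((r,s)\in\Z^2\bigr).
$$
By \eqref{eq:frs}, $F(r,s)=\theta\cdot f(|r/s|)$ whenever $(r,s)$ is admissible.

\smallskip
\emph{Step 1: the function $F$ is negligible.}
By Lemma \ref{lem:divisors}, only $o(X^2)$ pairs of $[-X,X]^2$ are not admissible. Each $u\in U$ comes from at most $4X$ pairs of this square. Hence \eqref{eq:hyp} shows that the sum of $\|F(r,s)\|^2$ over the square is $o(X^2)$. The Cauchy--Schwarz inequality gives the claim.

\smallskip
\emph{Step 2: isolating one term of $F$.}
Fix $i\in I$. Write $\Delta_hg(n)=g(n+h)-g(n)$. For $q\ge0$ and $\bh=(h_1,\dots,h_q)$, put
$$
G_q(z,n,\bh)=z\,\Delta_{h_1}\cdots\Delta_{h_q}g_i(n).
$$
This is a function on $\Z^{q+2}$. We claim that $G_p$ is negligible for $p=4k-2$.

Consider the commuting operators
$$
D_{j,h}\Phi(r,s)=\Phi(r+jh,s+h)-\Phi(r,s).
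$$
The operator $D_{j,h}$ sends $s\,g_j(r-js)$ to $h\,g_j(r-js)$, and a second operator $D_{j,h'}$ sends this to $0$. Let $j_1,\dots,j_p$ be a list in which each element of $I\setminus\{i\}$ occurs twice. Then
\begin{equation}\label{eq:diff}
D_{j_1,h_1}\cdots D_{j_p,h_p}D_{i,z}F(r,s)
=z\,\bigl(\Delta_{(j_1-i)h_1}\cdots\Delta_{(j_p-i)h_p}g_i\bigr)(r-is).
\end{equation}
As a function of $(r,s,z,\bh)\in\Z^{p+3}$, the left-hand side is a signed sum of $2^{p+1}$ functions $F\circ T$ with $T$ of rank $2$. It is negligible by Step 1 and Lemma \ref{lem:negl}. Put $M=(2k)!$ and compose \eqref{eq:diff} with the linear map
$$
(n,s,z,\bh)\longmapsto\Bigl(Mn+is,\ s,\ Mz,\ \frac{Mh_1}{j_1-i},\dots,\frac{Mh_p}{j_p-i}\Bigr),
$$
which has integer coefficients and rank $p+3$. By \eqref{eq:hom}, the right-hand side becomes $G_p(z,n,\bh)$. This proves the claim.

\smallskip
\emph{Step 3: if $G_{q+1}$ is negligible, then so is $G_q$.}
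Fix an integer $\lambda\ge2$. We use \eqref{eq:hom} and the identity $\Delta_{\lambda h}g(n)=\sum_{\nu=0}^{\lambda-1}\Delta_hg(n+\nu h)$ to get
\begin{equation}\label{eq:dilate}
G_q(z,n,\bh)=\lambda\,G_q(z,\lambda n,\lambda\bh)
=\lambda\sum_{\nu\in\{0,\dots,\lambda-1\}^q}G_q(z,\lambda n+\nu\cdot\bh,\bh).
\end{equation}
Let $n'$ stand either for $n$ or for one of the linear forms $\lambda n+\nu\cdot\bh$, and introduce a new variable $y$. We have
$$
G_q(z,n',\bh)-G_q(z,y,\bh)=G_{q+1}\bigl(z,y,(\bh,n'-y)\bigr).
$$
The map $(y,z,n,\bh)\mapsto(z,y,\bh,n'-y)$ has rank $q+3$, so this difference is negligible. By subtraction,
$$
G_q(z,\lambda n+\nu\cdot\bh,\bh)-G_q(z,n,\bh)
$$
is negligible for each $\nu$. Now \eqref{eq:dilate} shows that $(\lambda^{q+1}-1)G_q$ is negligible. If $q=0$, the choice $\lambda=2$ gives the result. If $q\ge1$, we use both $\lambda=2$ and $\lambda=2^{q+1}-1$. The two values of $\lambda^{q+1}-1$ are coprime, so $G_q$ is negligible by Lemma \ref{lem:negl}(a).

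\smallskip
\emph{Step 4: the values of $g_i$ at most integers.}
By Steps 2 and 3, the function $z\,g_i(n)$ is negligible for every $i\in I$. Applying Lemma \ref{lem:negl}(c) to the sum over $z$, we obtain a constant $c\in(0,1]$ such that
\begin{equation}\label{eq:most}
\sum_{|n|\le cX}\min\{1,\,X\|g_i(n)\|\}=o(X)\qquad(i\in I).
\end{equation}

\smallskip
\emph{Step 5: the values of $g_i$ at every integer up to $Y$.}
Fix $i\in\{1,\dots,k\}$ and put $Z=\lfloor cX/(4k)\rfloor$. Let $n$ be an integer with $1\le n\le Y$. All estimates in this step are uniform in $n$. Consider the pairs
$$
(r,s)=(n+is,\,s)\qquad(1\le s\le Z).
$$
For large $X$ they lie in $[1,X]^2$, and their quotients $r/s=i+n/s$ are distinct. The number $r-is=n$ divides $Q$. For each $j\in I\setminus\{i\}$, the numbers $r-js=n+(i-j)s$ are distinct and lie in $[-cX,cX]$. By Lemma \ref{lem:divisors}, all but $o(X)$ of these pairs are admissible. Hence \eqref{eq:hyp} and the Cauchy--Schwarz inequality give
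$$
\sum_{s=1}^Z\|F(n+is,s)\|=o(X).
$$
For $j\ne i$, the estimate \eqref{eq:most} gives
$$
\sum_{s=1}^Z\bigl\|s\,g_j\bigl(n+(i-j)s\bigr)\bigr\|=o(X).
$$
The remaining term of $F(n+is,s)$ is $s\theta_i/n$. Therefore $\sum_{s\le Z}\|s\theta_i/n\|=o(X)$, and Lemma \ref{lem:negl}(c) yields
$$
\|\theta_i/n\|=o(1/X)\qquad\text{uniformly for }1\le n\le Y.
$$
The case $n=1$ shows that $\theta_i$ lies within $o(1/X)$ of an integer $N_i$. For any $n\le Y$, the number $\theta_i$ lies within $o(1)$ of a multiple of $n$, and for large $X$ this multiple must be $N_i$. Thus $Q$ divides $N_i$.
\end{proof}

\section{Sets with many balanced elements}\label{sec:balanced}

\begin{proposition}\label{prop:egypt}
For every $k\ge1$ and every $v\in\Q^k$, there is a finite set $J$ of positive rational numbers, disjoint from $\{1,\dots,k\}$, such that
$$
\sum_{u\in J}\frac{2i}{u^2-i^2}=v_i\qquad(1\le i\le k).
$$
\end{proposition}

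\begin{proof}
Let $X$ be large, so that $v\in Q^{-1}\Z^k$, and let $V$ be given by Lemma \ref{lem:centre}. Put
$$
w=v-\sum_{u\in V}f(u)\in Q^{-1}\Z^k,\qquad
\rho=\frac12\sum_{u\in U}f(u)-w=O(1).
$$
Let $\mathcal N$ be the number of subsets $W\subset U$ with $\sum_{u\in W}f(u)=w$. It is enough to show that $\mathcal N>0$, since we can then take $J=V\cup W$.

Write $\mathbf e(x)=\exp(2\pi\sqrt{-1}\,x)$ and $\mathcal C=[-Q/2,Q/2]^k$. By \eqref{eq:frs} and the orthogonality of characters,
$$
\mathcal N=Q^{-k}\int_{\mathcal C}\mathbf e(-\theta\cdot w)\prod_{u\in U}\bigl(1+\mathbf e(\theta\cdot f(u))\bigr)\,d\theta.
$$
Taking real parts, we get $\mathcal N=2^{\#U}Q^{-k}\int_{\mathcal C}\Psi(\theta)\,d\theta$, where
$$
\Psi(\theta)=\cos(2\pi\theta\cdot\rho)\prod_{u\in U}\cos\bigl(\pi\theta\cdot f(u)\bigr).
$$

By \eqref{eq:U}, there is a constant $\eta>0$ such that, for large $X$, every factor of $\Psi$ is nonnegative on the ball $|\theta|\le\eta/X$. On the smaller ball $|\theta|\le X^{-3}$, each factor is $1-O(X^{-4})$, so $\Psi(\theta)\ge1/2$. Hence
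\begin{equation}\label{eq:major}
\int_{|\theta|\le\eta/X}\Psi(\theta)\,d\theta\gg X^{-3k}.
\end{equation}

We claim that for large $X$, every $\theta\in\mathcal C$ with $|\theta|>\eta/X$ satisfies
$$
\sum_{u\in U}\|\theta\cdot f(u)\|^2\ge k\log Q.
$$
Otherwise we could choose an exception $\theta$ for each $X$ in an infinite set. By \eqref{eq:Q}, these exceptions would satisfy \eqref{eq:hyp}. On $\mathcal C$ the distance from $\theta_i$ to $Q\Z$ is $|\theta_i|$, so Lemma \ref{lem:inverse} would give $|\theta|=o(1/X)$, a contradiction.

Since $|\cos\pi x|\le\exp(-2\|x\|^2)$, the claim gives $|\Psi(\theta)|\le Q^{-2k}$ on the part of $\mathcal C$ where $|\theta|>\eta/X$. This part contributes at most $Q^{-k}$ in absolute value to the integral. By \eqref{eq:Q} we have $Q^{-k}=o(X^{-3k})$, so \eqref{eq:major} shows that $\mathcal N>0$ for large $X$.
\end{proof}

\begin{proposition}\label{prop:balanced}
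For every $k\ge2$ there is a finite set $R$ of positive integers with at least $k$ balanced elements.
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:egypt} with
$$
v_i=-\sum_{1\le j\le k,\ j\ne i}\frac{2i}{j^2-i^2}.
$$
Then $1,\dots,k$ are balanced elements of $\{1,\dots,k\}\cup J$. Condition \eqref{eq:balanced} is homogeneous, so we may multiply this set by a common denominator.
\end{proof}

\section{Proof of the first part of Theorem \ref{th:main}}

Choose an integer $k>\kappa+2$, and let $R$ be given by Proposition \ref{prop:balanced}. Put $n=\#R$ and $m=2n$. Let $D\ge1$ be a common denominator of the rational numbers $c_u$ and $e_u$ of \S\ref{sec:form}. For positive integers $x,y$ and for $u\in R$, put
$$
a_{u,\pm}=x\pm uy,\qquad b_{u,\pm}=D(c_ux\pm e_uy).
$$
By Theorem \ref{th:TZ}, there are pairs $(x,y)$, with $x$ arbitrarily large and $1\le y\le x^{1/(6n)}$, for which the $m$ numbers $a_{u,\pm}$ are prime. These primes are pairwise distinct. Since $(c_u,e_u)\ne(0,0)$ and $x/y\to\infty$, the integers $b_{u,\pm}$ are nonzero for large $x$.

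The sum of all the $b_{u,\pm}$ is $2Dx\sum c_u=0$. So we may divide each $a_{u,\pm}$ by $y$ without changing $\Lambda$, which gives $\Lambda=Dy\,L_R(x/y)$. By Lemma \ref{lem:form},
$$
0<\Lambda\ll x^{3-4n}y^{4n-2},
$$
where the implied constants now depend on $R$, $D$ and $\kappa$.

We have $A\ll x$ and $B\ll x$. If $u$ is balanced, then $|b_{u,\pm}|\ll y$. Hence $\Pi\ll x^{4n-2k}y^{2k}$. Since $k\le n$, we obtain
$$
(AB)^\kappa\,\Pi\,\Lambda\ll x^{2\kappa+3-2k}\,y^{6n}\le x^{2(\kappa+2-k)}.
$$
The last exponent is negative, so $(AB)^\kappa\,\Pi\,\Lambda<1$ for large $x$. \qed

\begin{remark}
If the $a_i$ need not be prime, one can take $y=1$ and any large integer $x$. Theorem \ref{th:TZ} is then not needed.
\end{remark}

\section{Proof of the third part of Theorem \ref{th:main}}

For $t>1$ put
$$
\ell(t)=\frac12\log\frac{t+1}{t-1}=\frac12\int_{-1}^1\frac{dx}{t-x}=\frac1t+\frac1{3t^3}+\frac1{5t^5}+\cdots.
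$$
Let $P\in\Q[t]$ be the Legendre polynomial of degree $13$, normalized by $P(1)=1$. It is odd, its leading coefficient is positive, it is orthogonal on $[-1,1]$ to all polynomials of smaller degree, and
$$
\frac12\int_{-1}^1P(x)^2\,dx=\frac1{27}.
$$
The polynomial
$$
W(t)=\frac12\int_{-1}^1\frac{P(t)-P(x)}{t-x}\,dx
$$
has rational coefficients and degree $12$. Its integrand has degree $12$ in $x$, so it is orthogonal to $P(x)$. This gives the classical formula for the remainder of the Pad\'e approximant $W/P$:
\begin{align*}
P(t)\bigl(P(t)\ell(t)-W(t)\bigr)&=\frac12\int_{-1}^1\frac{P(t)P(x)}{t-x}\,dx\\
&=\frac12\int_{-1}^1\frac{P(x)^2}{t-x}\,dx=\frac1{27t}+O(t^{-3}).
\end{align*}
There is no term in $t^{-2}$ because $P^2$ is even. Thus
\begin{equation}\label{eq:pade}
\ell(t)=\frac{W(t)}{P(t)}+\frac1{27\,t\,P(t)^2}+O(t^{-29}).
\end{equation}
In particular $W(t)/P(t)=t^{-1}+O(t^{-3})$. Using this and the series for $\ell$, we find
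\begin{equation}\label{eq:second}
\begin{aligned}
3W(t)\,\ell\bigl(3P(t)\bigr)&=\frac{W(t)}{P(t)}+\frac{W(t)}{27P(t)^3}+O(t^{-53})\\
&=\frac{W(t)}{P(t)}+\frac1{27\,t\,P(t)^2}+O(t^{-29}).
\end{aligned}
\end{equation}

Let $D\ge1$ be a common denominator of the coefficients of $W$. For a large integer $t$, put
$$
a_1=\frac{t+1}{t-1},\qquad a_2=\frac{3P(t)+1}{3P(t)-1},\qquad b_1=D,\qquad b_2=-3D\,W(t).
$$
By \eqref{eq:pade} and \eqref{eq:second},
$$
\Lambda=2D\Bigl(\ell(t)-3W(t)\,\ell\bigl(3P(t)\bigr)\Bigr)=O(t^{-29}).
$$
If $\Lambda$ were $0$, taking heights would give
$$
(t+1)^D\ge H(a_1)^{b_1}=H(a_2)^{|b_2|}\ge2^{|b_2|}.
$$
This is impossible for large $t$, since $|b_2|\asymp t^{12}$.

Finally $H(a_1)\ll t$ and $H(a_2)\ll t^{13}$. Hence $\Pi^*\ll t^{2+26+12}=t^{40}$, while $B\asymp t^{12}$. For $0\le\eps<1/40$ we conclude that
$$
\frac{|\Lambda|\,(\Pi^*)^{1+\eps}}{B}\ll t^{40\eps-1}\longrightarrow0.
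$$
This completes the proof of Theorem \ref{th:main}. \qed

\begin{remark}
With the Legendre polynomial of degree $n$, the factor $3$ in \eqref{eq:second} has to be replaced by $\sqrt{(2n+1)/3}$. The smallest $n>1$ for which this number is rational is $13$.
\end{remark}

\section{Some numerical checks}\label{sec:numerical}

Part (ii) can be verified without Lemma \ref{lem:form}. The expansion of \eqref{eq:six} at infinity is $\sum_{j\ge1}(p_j-q_j)\,t^{1-2j}$, where
$$
p_j=\frac{35\,(49^j-1)}{j},\qquad
q_j=\frac{2\,\bigl(225\cdot7^{2j-1}-112\cdot5^{2j-1}-175\bigr)}{2j-1}.
$$
The first values are as follows.
$$
\begin{array}{c|ccccc}
j&1&2&3&4&5\\ \hline
p_j&1680&42000&1372560&50442000&1977326736\\
q_j&1680&42000&1372560&50442000&1969069200
\end{array}
$$
We recover the leading coefficient $p_5-q_5=8257536$. The four cancellations express the exactness of Simpson's rule, with nodes $1,25,49$, on polynomials of degree at most $3$.

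\smallskip
For $t=2^N+1$ we have
$$
\frac{\Lambda\,\Pi}{B}\sim\frac{2\cdot35^3\cdot112^2\cdot8257536}{t}\approx\frac{8.88\cdot10^{15}}{t}.
$$
So $\Lambda$ falls below $B/\Pi$ only when $t$ is about $10^{16}$, far beyond the range of a direct search.

\begin{thebibliography}{99}

\bibitem{BW} A.~Baker and G.~W\"ustholz, \emph{Logarithmic forms and group varieties}, J. reine angew. Math. \textbf{442} (1993), 19--62.

\bibitem{Bl} T.~F.~Bloom, \emph{On a density conjecture about unit fractions}, arXiv:2112.03726.

\bibitem{Ch} G.~V.~Chudnovsky, \emph{Linear forms in logarithms of rational numbers: an ineffective measure with the best possible exponent}, arXiv:2611.30820.

\bibitem{Cr} E.~S.~Croot III, \emph{On a coloring conjecture about unit fractions}, Ann. of Math. (2) \textbf{157} (2003), 545--556.

\bibitem{HLPT} F.~Halter-Koch, G.~Lettl, A.~Peth\H{o} and R.~F.~Tichy, \emph{Thue equations associated with Ankeny--Brauer--Chowla number fields}, J. London Math. Soc. (2) \textbf{60} (1999), 1--20.

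\bibitem{HPZ} T.~Hilgart, C.~Premstaller and V.~Ziegler, \emph{Complete resolution of a family of twisted Thue equations}, arXiv:2608.20995.

\bibitem{HZ} T.~Hilgart and V.~Ziegler, \emph{On a conjecture of Levesque and Waldschmidt}, I and II, arXiv:2306.11331 and arXiv:2404.18642.

\bibitem{IL} B.-H.~Im and M.~Larsen, \emph{Waring's problem for rational functions in one variable}, arXiv:1801.06770.

\bibitem{La} S.~Lang, \emph{Elliptic curves: Diophantine analysis}, Grundlehren der mathematischen Wissenschaften \textbf{231}, Springer, 1978, Introduction to Chapters X and XI.

\bibitem{LW} C.~Levesque and M.~Waldschmidt, \emph{A family of Thue equations involving powers of units of the simplest cubic fields}, J. Th\'eor. Nombres Bordeaux \textbf{27} (2015), 537--563.

\bibitem{Ma} E.~M.~Matveev, \emph{An explicit lower bound for a homogeneous rational linear form in the logarithms of algebraic numbers.~II}, Izv. Math. \textbf{64} (2000), 1217--1269.

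\bibitem{P} H.~Pasten, \emph{On the arithmetic case of Vojta's conjecture with truncated counting functions}, arXiv:2205.07841.

\bibitem{TZ} T.~Tao and T.~Ziegler, \emph{The primes contain arbitrarily long polynomial progressions}, Acta Math. \textbf{201} (2008), 213--305; erratum, ibid. \textbf{210} (2013), 403--404.

\bibitem{T} E.~Thomas, \emph{Complete solutions to a family of cubic Diophantine equations}, J. Number Theory \textbf{34} (1990), 235--250.

\bibitem{W1} M.~Waldschmidt, \emph{Diophantine approximation on linear algebraic groups}, Grundlehren der mathematischen Wissenschaften \textbf{326}, Springer, 2000.

\bibitem{W2} M.~Waldschmidt, \emph{Open Diophantine problems}, Mosc. Math. J. \textbf{4} (2004), 245--305.

\end{thebibliography}

\end{document}
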